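# THE CUBIC MOMENT OF QUADRATIC DIRICHLET L–FUNCTIONS WITH LITTLE OR NO SMOOTHING

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the Dirichlet series $\sum_d L(\frac12,\chi_d)^3|d|^{-w}$ in mean square on every line $\Re w>\frac12$, saving a full power of $|w|$ over the convexity bound at $\Re w=\frac12$. For the cubic moment with weight $1-|d|/x$, this gives a secondary term of size $x^{3/4}$ and lowers the error exponent from $4/5$ to $5/8$. For the unweighted moment, it shows that the error has root mean square $x^{3/4+o(1)}$. If the recently proved Riemann hypothesis for Dirichlet $L$-functions is also used, the weighted exponent becomes $3/5$ and the unweighted exponent drops from $0.853\ldots$ to $4/5$. The tools are the functional equations of twisted multiple Dirichlet series of type $D_4$ and a new hybrid large sieve inequality.

## §1. Introduction

The cubic moment of quadratic Dirichlet $L$-functions is governed by the series
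$$Z(w)=\sum_d \frac{L(\frac12,\chi_d)^3}{|d|^w},$$
where $d$ runs over the fundamental discriminants, including $1$. The poles of $Z$ determine the moment when the weight is smooth. For a rough weight one also needs good control of $Z$ on vertical lines. We study the weights $(1-|d|/x)^\kappa$ with $\kappa\ge0$, and write
$$\sum_{|d|\le x}L(\tfrac12,\chi_d)^3\Big(1-\frac{|d|}{x}\Big)^{\kappa}=xP_\kappa(\log x)+b_\kappa x^{3/4}+\mathcal E_\kappa(x). \tag{1.1}$$
The two main terms are the residues at $w=1$ and $w=\frac34$ of
$$Z(w)H_\kappa(w)x^w,\qquad H_\kappa(w)=\frac{\Gamma(w)\Gamma(\kappa+1)}{\Gamma(w+\kappa+1)}.$$
The polynomial $P_\kappa$ has degree six, and we shall see that $b_\kappa<0$.

The first asymptotic formula for the cubic moment is due to Soundararajan [So]. Diaconu, Goldfeld and Hoffstein [D–G–H, Theorem 1.1] gave the estimates
$$\mathcal E_1(x)\ll x^{4/5+\epsilon},\qquad \mathcal E_0(x)\ll x^{0.853366\ldots+\epsilon}, \tag{1.2}$$
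and conjectured that $\mathcal E_0(x)\ll x^{1/2+\epsilon}$. Zhang [Z] studied the secondary term conditionally. For smooth weights and the discriminants $8d$, Young [Y] reached the exponent $\frac34$. Diaconu and Whitehead [D–W] then reached $\frac23$ and established the secondary term. Neither result improves (1.2). The growth bound in [D–W] is $|w|^{5(1-\Re w)+\epsilon}$, as in [D–G–H], and this stops the contour for $\kappa=1$ at $\Re w=\frac45$. The problem of removing the smoothing is raised in [Y].

One of our estimates uses the Lindelöf bound
$$L(\tfrac12,\chi_d)\ll_\epsilon |d|^\epsilon. \tag{1.3}$$
This follows [I–K, Corollary 5.20] from the statement that Dirichlet $L$-functions have no zeros in $\Re s>\frac12$. That statement was proved, with a formal verification, by Alpöge and Claude [A]; written accounts are [L] and [Ba]. Since that work is very recent, we confine its use to part (b) of the following theorem. Nothing else in the paper depends on it.

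**Theorem 1.1.** *Let $0\le\kappa\le\frac32$ and $\epsilon>0$.*

*(a) We have $\mathcal E_\kappa(x)\ll x^{(7-2\kappa)/8+\epsilon}$. In particular $\mathcal E_1(x)\ll x^{5/8+\epsilon}$ and $\mathcal E_{3/2}(x)\ll x^{1/2+\epsilon}$.*

*(b) Given (1.3), we have $\mathcal E_\kappa(x)\ll x^{(4-\kappa)/5+\epsilon}$. In particular*
$$\sum_{|d|\le x}L(\tfrac12,\chi_d)^3\Big(1-\frac{|d|}{x}\Big)=xP_1(\log x)+b_1x^{3/4}+O_\epsilon\big(x^{3/5+\epsilon}\big),$$
$$\sum_{|d|\le x}L(\tfrac12,\chi_d)^3=xP_0(\log x)+O_\epsilon\big(x^{4/5+\epsilon}\big).$$

On average over $x$ we can determine the exact exponent in the last formula.

**Theorem 1.2.** *For $0\le\kappa\le1$ and $\epsilon>0$,*
$$\Big(\frac1X\int_X^{2X}\mathcal E_\kappa(x)^2\,dx\Big)^{1/2}\ll X^{(3-\kappa)/4+\epsilon}.$$
*Moreover, for all large $X$,*
$$X^{3/4}\ll\Big(\frac1X\int_X^{2X}\Big|\sum_{|d|\le x}L(\tfrac12,\chi_d)^3-xP_0(\log x)\Big|^2dx\Big)^{1/2}\ll X^{3/4+\epsilon}.$$

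**Remark:** We do not prove the conjecture $\mathcal E_0(x)\ll x^{1/2+\epsilon}$. We obtain its exponent in mean square for $\kappa=1$, and for every $x$ when $\kappa=\frac32$.

**Remark:** For $\kappa=0$, part (a) gives $\frac78$, which is larger than the exponent in (1.2). However, we have been unable to recover that exponent from §4.6 of the arXiv version of [D–G–H]. At $r=1$, Propositions 4.17 and 4.18 there give the errors $x^{(1+\theta_0)/2}$, $x^{(3-\theta_0)/2}/T$ and $T^{9/2}$, and the largest of these is at least $x^{9/10}$. Part (b) improves (1.2) as stated.

Both theorems come from the following estimate.

**Theorem 1.3.** *The function $Z(w)$ is meromorphic in $\Re w>\frac12$. Its only poles there are a pole of order seven at $1$ and a simple pole with negative residue at $\frac34$. For $\frac12+\epsilon\le\sigma\le2$,*
$$\int_{1\le|t|\le T}|Z(\sigma+it)|^2\,dt\ll_\epsilon T^{4+\epsilon},$$
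*and $Z(\sigma+it)\ll_\epsilon|t|^{2+\epsilon}$ for $|t|\ge1$.*

The growth bound of [D–G–H], extended to $\sigma=\frac12$, would give $T^6$ in place of $T^4$.

The idea is as follows. After correction factors are inserted, $Z$ is the specialization of a series in four variables with a group of functional equations of type $D_4$. One element of this group takes $Z(\frac12+it)$ to a series of the shape
$$\sum_d \frac{L(\frac12,\chi_d)^2}{|d|^{1/2}}\cdot |d|^{it}L(\tfrac12+2it,\chi_d).$$
For $|t|\le T$ this series has effective length $T^4$ instead of $T^5$, and the first factor does not depend on $t$. The second factor is essentially a Fourier coefficient of an Eisenstein series of half-integral weight [G–H]. One therefore expects a large sieve inequality for it, like those of [D–I]. In Section 2 we prove such an inequality with an extra average over quadratic twists. That average lets us remove the correction factors at no cost. Section 3 constructs the twisted series, Section 4 proves Theorem 1.3, and Section 5 deduces Theorems 1.1 and 1.2.

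Several ingredients are borrowed. The correction factors come from the averaging method of Chinta and Gunnells [C–G–1], [C–G–2]. The continuation argument is that of [B–F–H] and [D–G–H]. Blomer [Bl] combined functional equations with Heath-Brown's large sieve to bound a double Dirichlet series on vertical lines. The use of the small size of the correction factors in the squarefree sieve goes back to [D–W].

## §2. A large sieve inequality

### §2.1 Preliminaries

The value of $\epsilon$ may change from line to line, and $A$ is an arbitrarily large constant. We write $n\sim N$ for $N\le n<2N$, and $\widetilde V$ for the Mellin transform of $V$.

Fix a finite set $S$ of places of $\mathbb Q$ containing $2$ and $\infty$. Let $M$ be the product of the primes in $S$, and let $E$ be the set of positive and negative divisors of $M$. A starred sum runs over positive squarefree integers prime to $M$. The letter $D$ always denotes a squarefree integer of either sign. We write $D=eD'$ with $e\in E$ and $D'>0$ prime to $M$. For any integer $k\neq0$ and odd $n>0$, put $\chi_k(n)=(\frac kn)$ and
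$$L_S(s,\chi_k)=\sum_{(n,M)=1}\chi_k(n)n^{-s}.$$

Let $\mathcal G=\prod_{q\in S}\mathbb Q_q^\times/\mathbb Q_q^{\times2}$. For $a\in\mathcal G$, let $L_q(s,a)$ and $\mathfrak f_q(a)$ be the $L$-factor and conductor of the local character $(a,\cdot)_q$, with $\mathfrak f_\infty=1$. The functional equation reads
$$L_S(\tfrac12+z,\chi_D)=\gamma_z(D)\,D'^{-z}L_S(\tfrac12-z,\chi_D),\qquad \gamma_z(a)=\prod_{q\in S}\mathfrak f_q(a)^{-z}\frac{L_q(\frac12-z,a)}{L_q(\frac12+z,a)}. \tag{2.1}$$
The function $\gamma_z(a)$ is holomorphic for $\Re z<\frac12$ and has modulus one on $\Re z=0$. By Stirling's formula,
$$\gamma_z(a)\ll(1+|z|)^{-\Re z}\qquad(-A\le\Re z\le\tfrac14). \tag{2.2}$$

We use two results of Heath-Brown [H–B, Corollary 2 and Theorem 2]. For complex numbers $b_n$ supported on odd $n\le N$,
$$\sum_{|D|\le K}\Big|\sum_n b_n\chi_D(n)\Big|^2\ll(KN)^\epsilon(K+N)\sum_{n_1n_2=\square}|b_{n_1}b_{n_2}|. \tag{2.3}$$
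Also,
$$\sum_{|D|\le K}L_S(\tfrac12,\chi_D)^4\ll K^{1+\epsilon}. \tag{2.4}$$

In this section $f$ and $g$ denote sequences supported on squarefree $\ell\le R$ prime to $M$. Put
$$f[k]=\sum_\ell f_\ell\chi_k(\ell),\qquad \|f\|_r^2=\sum_{r\mid\ell}|f_\ell|^2,\qquad\|f\|=\|f\|_1.$$
Cauchy's inequality and the divisor bound give $\sum_jj^{-1/2}\|f\|_{jr}\ll R^\epsilon\|f\|_r$ and $\sum_r\|f\|_r^2\ll R^\epsilon\|f\|^2$. Hence
$$\sum_{r_1,r_2,r_3}\frac{\|f\|_{r_1r_3}\|g\|_{r_2r_3}}{(r_1r_2)^{1/2}}\ll R^\epsilon\|f\|\|g\|. \tag{2.5}$$
Suppose $\ell_1=r_1r_3$ and $\ell_2=r_2r_3$ with $r_3=(\ell_1,\ell_2)$. If $\ell_1\ell_2n_1n_2$ is a square, then $n_1n_2$ is $r_1r_2$ times a square. So (2.5) implies
$$\sum_{\substack{n_1,n_2\le N\\ \ell_1\ell_2n_1n_2=\square}}\frac{|f_{\ell_1}g_{\ell_2}|}{(n_1n_2)^{1/2}}\ll(NR)^\epsilon\|f\|\|g\|. \tag{2.6}$$

We next record the approximate functional equation. Let $0\le\Re z\le\epsilon$, $|z|\ll T$, $D'\le D_0$, and $1\le T,D_0\le Q$. By (2.1) and a contour shift, $L_S(\frac12+z,\chi_D)$ equals
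$$\frac1{2\pi i}\int_{(1)}\Big\{L_S(\tfrac12+z+v,\chi_D)+\frac{\gamma_{z-v}(D)}{T^vD'^{z}}L_S(\tfrac12-z+v,\chi_D)\Big\}(D'T)^{v/2}\Big(1-\frac{v^2}{(z-\frac12)^2}\Big)e^{v^2}\frac{dv}v.$$
Expand the series and insert a smooth dyadic partition of unity $\sum_NV(n/N)=1$. The blocks with $N>(D_0T)^{1/2}Q^\epsilon$ contribute $O(Q^{-A})$, as one sees by moving the contour to the right. In the other blocks, move to $\Re v=\epsilon$. Thus, up to $O(Q^{-A})$, the $L$-value is a sum over $N$ of integrals over $v$ of the two expressions
$$D'^{v/2}\sum_{(n,M)=1}\frac{\chi_D(n)}{n^{1/2+z}}V_v\Big(\frac nN\Big),\qquad D'^{v/2-z}\sum_{(n,M)=1}\frac{\chi_D(n)}{n^{1/2-z}}V_v\Big(\frac nN\Big). \tag{2.7}$$
Here $V_v(x)=x^{-v}V(x)$. The weights in these integrals are $O(Q^\epsilon e^{-|v|})$, and depend on $D$ only through its class in $\mathcal G$.

For the rest of this section, $e\in E$, $m$ is positive, squarefree and prime to $M$, and $K,R,T\ge1$.

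**Lemma 2.1.** *For $\frac12\le\Re s\le\frac12+\epsilon$,*
$$\sum_{\substack{|k|\le K\\ k\text{ squarefree}}}\big|L_S(s,\chi_{emk})f[k]\big|^2\ll(mKR|s|)^\epsilon\big(K+R(mK|s|)^{1/2}\big)\|f\|^2.$$

**Proof:** Fix $j=(k,mM)$, which can be done in $O(m^\epsilon)$ ways. The squarefree part $D$ of $emk$ is then a fixed integer times $k/j$, and $L_S(s,\chi_{emk})\ll m^\epsilon|L_S(s,\chi_D)|$. Insert (2.7) and multiply by $f[k]$. This gives a sum in the character $\chi_{k/j}$ whose length is at most $R(mK|s|)^{1/2}$, up to an $\epsilon$-power. Now apply (2.3) and (2.6). ∎

### §2.2 A twisted second moment

Let $V$ and $W$ be smooth and supported in $[\frac12,4]$. Put $Q=2mKRT$, and for $N\ll Q$ define
$$U_t(d)=\sum_{(n,M)=1}\frac{\chi_{emd}(n)}{n^{1/2+it}}V\Big(\frac nN\Big).$$

**Lemma 2.2.** *Let $\tau,t_1,t_2\in[-2T,2T]$ and $\eta=\min(|t_1-\tau|,|t_2+\tau|)$. With $d$ running over all positive integers,*
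$$\sum_{d}W\Big(\frac dK\Big)d^{i\tau}f[d]\,U_{t_1}(d)\,\overline{g[d]\,U_{t_2}(d)}\ll Q^\epsilon\|f\|\|g\|\Big(\frac K{(1+|\tau|)^2}+RNT^{1/2}+R(mKT)^{1/2}+\frac{K^{1/2}NR}{(1+\eta)^A}\Big).$$
*The implied constant depends polynomially on finitely many derivatives of $V$.*

**Proof:** For odd $c$, write $\sum_{a\bmod c}(\frac ac)e^{2\pi iak/c}=\varepsilon_cG_k(c)$, where $\varepsilon_c$ is $1$ or $i$ according as $c\equiv1$ or $3\pmod 4$. By [So, Lemma 2.3], $G_k$ is multiplicative. If $p^a\parallel k$, then
$$G_k(p^b)=\begin{cases}\varphi(p^b)&b\le a,\ b\text{ even},\\ -p^a&b=a+1\text{ even},\\ \big(\frac{k/p^a}p\big)p^{a+1/2}&b=a+1\text{ odd},\\0&\text{otherwise.}\end{cases}$$
Apply Poisson summation modulo $c$. Write each nonzero frequency as $kj^2$ with $k$ squarefree, and express the Fourier transform as a Mellin integral. This gives
$$\begin{aligned}\sum_dW\Big(\frac dK\Big)d^{i\tau}\chi_d(c)={}&\mathbf 1_{c=\square}\frac{\varphi(c)}cK^{1+i\tau}\widetilde W(1+i\tau)\\&+\sum_{k}\frac{\varepsilon_c}{2\pi i}\int_{(\sigma)}K^{1-v+i\tau}\widetilde W(1-v+i\tau)\frac{\Gamma(v)\zeta(2v)}{(2\pi ik)^v}c^{v-1/2}\,\mathfrak g_k(c)\,dv,\end{aligned} \tag{2.8}$$
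where
$$\mathfrak g_k(c)=\zeta(2v)^{-1}c^{-1/2}\sum_{j\ge1}G_{kj^2}(c)j^{-2v}.$$
Any $\sigma>\frac12$ may be chosen, separately for each $k$.

The function $\mathfrak g_k$ is multiplicative. With $Y=p^{1-2v}$, the table gives
$$\mathfrak g_k(p^{2b+1})=(1-p^{-2v})\chi_k(p)Y^b,\qquad \mathfrak g_k(p^{2b+2})=\begin{cases}(1-p^{-1})Y^{b+1}&p\nmid k,\\Y^{b+1}-Y^b&p\mid k,\end{cases}$$
for $b\ge0$. In particular $|\mathfrak g_k(p^b)|\le2$.

We use (2.8) with $c=\ell_1\ell_2n_1n_2$. By (2.6), the zero frequency gives the first term of the lemma. The factor $\varepsilon_c$ is a linear combination of $1$ and $\chi_{-1}(c)$. It can therefore be dropped, after possibly replacing $e$ by $-e$ and twisting $f$ and $g$.

Open the two weights $V$ by Mellin inversion, with variables $\xi_1,\xi_2$. Put
$$s_1=1-v+it_1+\xi_1,\qquad s_2=1-v-it_2+\xi_2.$$
The formulas for $\mathfrak g_k$ show that
$$\sum_{(n_1n_2,M)=1}\frac{\chi_{em}(n_1n_2)\,\mathfrak g_k(\ell_1\ell_2n_1n_2)}{n_1^{s_1}n_2^{s_2}}=L_S(s_1,\chi_{emk})L_S(s_2,\chi_{emk})\prod_{p\notin S}\big(\chi_k(p^\nu)+\rho_{p,\nu}\big), \tag{2.9}$$
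where $p^\nu\parallel\ell_1\ell_2$. When $v,s_1,s_2$ have real parts at least $\frac12+\epsilon$, we have uniformly in $k$
$$\rho_{p,0}\ll p^{-1-2\epsilon},\qquad\rho_{p,1}\ll p^{-1/2},\qquad\rho_{p,2}\ll1.$$
Move the $\xi_j$ contours to $\Re s_j=\frac12+\epsilon$. The integrand decays rapidly in $v-i\tau$, $\xi_1$ and $\xi_2$. Also $\Gamma(v)(2\pi ik)^{-v}\ll|v|^{\sigma-1/2}|k|^{-\sigma}$.

Poles are crossed only when $k=em$, and they lie at $\xi_1=v-it_1$ and $\xi_2=v+it_2$. For this $k$, take $\sigma=\frac12+\epsilon$, sum trivially over $\ell_1,\ell_2$, and use the convexity bound for $\zeta$. The residues and integrals together are
$$\ll Q^\epsilon K^{1/2}R\big(T^{1/4}+N^{1/2}(1+\eta)^{-A}\big)^2\|f\|\|g\|,$$
which is admissible.

Now take the remaining $k$ with $|k|\sim K'$. Absorb $(\ell_j/R)^{v-1/2}$ into $f$ and $g$. Expand the product in (2.9), letting $r$ be the product of the primes at which $\rho_{p,\nu}$ is chosen. Write $r=r_0r_1r_2r_3$ with $(\ell_1,r)=r_1r_3$ and $(\ell_2,r)=r_2r_3$. The corresponding term is
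$$\chi_k\Big(\frac{\ell_1}{r_1r_3}\Big)\chi_k\Big(\frac{\ell_2}{r_2r_3}\Big)$$
times a coefficient $\ll R^\epsilon r_0^{-1-\epsilon}(r_1r_2)^{-1/2}$, which has no further dependence on $\ell_1,\ell_2$. The sums over $\ell_1$ and $\ell_2$ are now separated.

Cauchy's inequality in $k$, Lemma 2.1 and (2.5) bound this range of $k$ by
$$(K'Q)^\epsilon K^{1/2}\Big(\frac{K^*}{K'}\Big)^{\sigma-1/2}\big(K'^{1/2}+R(mT)^{1/2}\big)\|f\|\|g\|,\qquad K^*=\frac{N^2R^2T}K.$$
Take $\sigma=\frac12+\epsilon$ if $K'\le K^*$, and $\sigma=2$ otherwise. Summing over dyadic $K'$ gives the second and third terms of the lemma. ∎

### §2.3 Two consequences

**Proposition 2.3.** *For arbitrary complex numbers $a_d$,*
$$\sum_{\ell\le R}{}^{*}\int_{-T}^T\Big|\sum_{\substack{d\sim K\\(d,m)=1}}{}^{\!\!*}\ a_d\,\chi_d(\ell)\,d^{it}L_S(\tfrac12+2it,\chi_{emd})\Big|^2dt\ll(mKRT)^\epsilon\big(K+mR^2T^4\big)\sum_d|a_d|^2.$$

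**Proof:** By duality it suffices to prove, for sequences $f_t$ depending on $t$, that
$$\sum_d{}^{*}\Big|\int_{-T}^T d^{it}L_S(\tfrac12+2it,\chi_{emd})f_t[d]\,dt\Big|^2\ll Q^\epsilon(K+mR^2T^4)\int_{-T}^T\|f_t\|^2dt.$$
For the range $|t|\le Q^\epsilon$ this follows from Cauchy's inequality and Lemma 2.1.

Next consider either of the intervals $J=\pm[Q^\epsilon,T]$. Fix the class of $d$ in $\mathcal G$ and insert (2.7) with $z=2it$, so that $N\ll(mKT)^{1/2}Q^\epsilon$. Absorb into $f_t$ all factors that do not depend on $d$. The second expression in (2.7) becomes the first under $t\mapsto-t$. By positivity, it is enough to bound
$$\sum_{d\ge1}W\Big(\frac dK\Big)\Big|\int_Jd^{it}U_{2t}(d)f_t[d]\,dt\Big|^2,$$
where $W\ge\mathbf 1_{[1,2]}$.

Open the square and apply Lemma 2.2 with $\tau=t-t'$, $t_1=2t$ and $t_2=2t'$. Then $\eta=|t+t'|\ge Q^\epsilon$, so the last term of that lemma is negligible. We obtain
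$$Q^\epsilon\int_J\int_J\Big(\frac K{(1+|t-t'|)^2}+RT(mK)^{1/2}\Big)\|f_t\|\|f_{t'}\|\,dt\,dt'\ll Q^\epsilon\big(K+RT^2(mK)^{1/2}\big)\int_J\|f_t\|^2dt.$$
Finally, $RT^2(mK)^{1/2}\le K+mR^2T^4$. ∎

The next estimate is weaker than [D–G–H, Proposition 4.16], but it is all we need and it follows at once.

**Proposition 2.4.** *If $0\le y\le x$ and $x^{2/3}\le H\le x$, then, summing over fundamental discriminants,*
$$\sum_{y<|d|\le y+H}L(\tfrac12,\chi_d)^2\ll Hx^\epsilon.$$

**Proof:** If $y\le H$, use (2.4). Otherwise put $T=y/H\le y^{1/3}$. Fix the class in $\mathcal G$ of the squarefree part $D$ of $d$. Then $D'$ lies in an interval $(K,K+K/T]$ with $K\asymp y$. Use (2.7) at the central point, with $N\ll K^{1/2+\epsilon}$.

The nonnegative function
$$n\mapsto W\Big(\frac nK\Big)\frac1T\int_{-T}^T\Big(1-\frac{|\tau|}T\Big)\Big(\frac nK\Big)^{i\tau}d\tau$$
is $\gg1$ on this interval. Apply Lemma 2.2 with $m=R=1$ and $t_1=t_2=0$. The sum is $\ll x^\epsilon(K/T+(KT)^{1/2})\ll Hx^\epsilon$. ∎

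## §3. Twisted multiple Dirichlet series

### §3.1 The correction factors

Let $\mathbf x=(x_1,x_2,x_3,x_4)$, and write $y=x_4$. For $i\le3$, let $\sigma_i$ send $x_i$ to $1/x_i$ and $y$ to $x_iy$. Let $\sigma_4$ send $y$ to $1/y$ and each of $x_1,x_2,x_3$ to its product with $y$. These involutions generate the Weyl group $\mathcal W$ of type $D_4$, whose longest element inverts every $x_i$. The monomials $\mathbf x^\alpha$ attached to the twelve positive roots are
$$x_1,\quad x_2,\quad x_3,\qquad y\prod_{i\in I}x_i\quad(I\subset\{1,2,3\}),\qquad x_1x_2x_3y^2.$$

Let $u$ be a further variable, and put
$$a(x)=\frac{(1-u^2)x^2}{x^2-u^2},\qquad b(x)=\frac{ux(1-x^2)}{x^2-u^2},\qquad\text{so that}\qquad a(x)\pm b(x)=\frac{1\mp ux}{1\mp u/x}.$$
Define matrices, with rows and columns numbered $0,1,2$, by
$$A_1(x)=A_2(x)=A_3(x)=\begin{pmatrix}a(x)&b(x)&0\\b(x)&a(x)&0\\0&0&x\end{pmatrix},\qquad A_4(x)=\begin{pmatrix}a(x)&0&b(x)\\0&x&0\\b(x)&0&a(x)\end{pmatrix}.$$
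Let $A_i^0(x)$ be the diagonal matrix obtained by setting $u=0$.

**Proposition 3.1.** *There is a $3\times3$ matrix $F=(F_{jk})$ of rational functions of $u$ and $\mathbf x$ with the following properties.*

*(a) $A_i(x_i)F(\mathbf x)=F(\sigma_i\mathbf x)A_i^0(x_i)$ for $1\le i\le4$.*

*(b) The matrix $F\prod_{\alpha>0}(1-u^2\mathbf x^{2\alpha})$ has polynomial entries. Moreover $F=I$ when $u=0$, and also when $\mathbf x=0$.*

*(c) Changing the sign of $(x_1,x_2,x_3)$, of $y$, or of $u$ conjugates $F$ by $\operatorname{diag}(1,-1,1)$, $\operatorname{diag}(1,1,-1)$, or $\operatorname{diag}(1,-1,-1)$ respectively.*

**Proof:** This is the Chinta–Gunnells construction in matrix form. Put
$$(\mathcal T_iF)(\mathbf x)=A_i(x_i)^{-1}F(\sigma_i\mathbf x)A_i^0(x_i).$$
We have $A_i(x)A_i(1/x)=I$, and the matrices $A_1(x)$ commute with one another. Also
$$A_1(y)A_4(xy)A_1(x)=A_4(x)A_1(xy)A_4(y).$$
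Indeed, up to exchanging $x$ and $y$, the nontrivial entries of this relation are
$$a(y)a(xy)b(x)+xy\,a(x)b(y)=y\,a(x)b(xy),\qquad b(x)b(y)a(xy)+xy\,a(x)a(y)=xy\,a(xy).$$
Both follow on clearing denominators. Hence the $\mathcal T_i$ define an action of $\mathcal W$.

Let $\Delta=\prod_{\alpha>0}(1-\mathbf x^{2\alpha})$, and define
$$F=\sum_{w\in\mathcal W}\mathcal T_w(\Delta^{-1}I).$$
Then (a) holds. If a matrix $F'$ has the symmetries (c), then so does $A_i^0(x_i)^{-1}F'(\sigma_i\mathbf x)A_i^0(x_i)$. The matrix $A_i(x_i)^{-1}A_i^0(x_i)$ has them too. So each $\mathcal T_i$ preserves these symmetries, and (c) follows.

We have $\Delta(\sigma_i\mathbf x)=-x_i^{-2}\Delta(\mathbf x)$. The term of $F$ belonging to a reduced word $i_1,\dots,i_n$ is therefore
$$\Delta^{-1}\prod_{j=1}^n\big(-\mathbf x^{2\beta_j}A_{i_j}(\mathbf x^{-\beta_j})\big)\prod_{j=1}^nA_{i_j}^0(\mathbf x^{\beta_j}),$$
where the $\beta_j$ are distinct positive roots. The matrix $(1-u^2x^2)x^2A_i(1/x)$ is polynomial and vanishes at $x=0$. Thus $F=I$ at $\mathbf x=0$, and $\Delta F\prod(1-u^2\mathbf x^{2\alpha})$ is polynomial. At $u=0$ we get $F=\sum_w\Delta(w\mathbf x)^{-1}I=I$, by the Weyl denominator formula.

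It remains to exclude poles along $\Delta=0$. The matrix $F'=(1-x_i^2)F$ satisfies $\mathcal T_iF'=-x_i^{-2}F'$. On $x_i=1$ we plainly have $\mathcal T_iF'=F'$. On $x_i=-1$ the same holds by (c). So $F'$ vanishes on both hypersurfaces, and $F$ has no pole along them. Every root is conjugate to a simple root, so (a) gives the same conclusion along each hypersurface $\mathbf x^\alpha=\pm1$. ∎

For $\chi=\pm1$, put
$$\Phi_k(\chi)=(F_{0k}+\chi F_{1k})\prod_{i=1}^3(1-\chi ux_i).$$
Put $\Phi_k(0)=F_{2k}/(uy)$ for $k=0,1$, and $\Phi_2(0)=F_{22}$. By (b) and (c), each of these is a polynomial divided by $\prod(1-u^2\mathbf x^{2\alpha})$.

The series without correction factors corresponds to the column vector $\Psi$ given by
$$\Psi_0\pm\Psi_1=\prod_{i=1}^3(1\mp ux_i)^{-1},\qquad\Psi_2=uy.$$
Let $(c_0,c_1,c_2)^t=F^{-1}\Psi$. The exponents of $u$ in (3.3) below are exactly what the sieve will require.

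**Proposition 3.2.** *We have*
$$\Phi_0(\chi)\big|_{y=0}=1\quad(\chi=0,\pm1),\qquad(1\mp uy)(F_{00}\pm F_{20})\big|_{x_1=x_2=x_3=0}=1. \tag{3.1}$$
*There is $u_0>0$ such that, for $0<u\le u_0$, all $|x_i|\le1$ and $\chi=0,\pm1$,*
$$\Phi_0(\chi)=1+O(u^2|y|),\qquad\Phi_1(\chi)=\chi+O(u),\qquad\Phi_2(\chi)=O(1), \tag{3.2}$$
$$c_0=1+O(u^2|y|),\qquad c_1=O(u^3|y|),\qquad c_2=O(u^5|y|). \tag{3.3}$$

**Proof:** By (b), the Taylor coefficients in $u$ of $F$ and of the $\Phi_k$ are polynomials in $\mathbf x$. By (a), each $\Phi_0(\chi)$ is invariant under $\sigma_1,\sigma_2,\sigma_3$. On $y=0$ its Taylor coefficients are thus polynomials invariant under each $x_i\mapsto1/x_i$, so they are constant. In the same way $(1\mp uy)(F_{00}\pm F_{20})$ is invariant under $\sigma_4$, and is independent of $y$ on $x_1=x_2=x_3=0$.

Evaluating at $\mathbf x=0$ gives the second formula of (3.1), and the first for $\chi=\pm1$. The second formula shows that $F_{20}=uy/(1-u^2y^2)$ on $x_1=x_2=x_3=0$. This settles $\chi=0$.

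We next use a uniqueness statement. Suppose $k\in\{1,2\}$, and a polynomial $\phi$ satisfies $\phi(\sigma_i\mathbf x)=A_i^0(x_i)_{kk}\,\phi(\mathbf x)$ for all $i$. Applying the longest element gives $\phi(\mathbf x^{-1})=\mathbf x^\beta\phi(\mathbf x)$, where $\mathbf x^\beta$ is a nonconstant monomial with nonnegative exponents. This forces $\phi=0$.

Let $\eta_1,\eta_2$ be the complete symmetric polynomials of degrees $1,2$ in $x_1,x_2,x_3$. By (c), the first column of $F$ is
$$\big(1+u^2g_0+O(u^4),\ \ uf_1+O(u^3),\ \ uf_2+u^3g_2+O(u^5)\big)^t.$$
To first order in $u$, (a) says, for $i\le3$,
$$f_1(\sigma_i\mathbf x)=f_1+x_i^{-1}-x_i,\quad f_1(\sigma_4\mathbf x)=yf_1,\quad f_2(\sigma_i\mathbf x)=x_if_2,\quad f_2(\sigma_4\mathbf x)=f_2+y^{-1}-y.$$
By uniqueness, $f_1=\eta_1$ and $f_2=y$.

For $i\le3$ the vector $\Psi$ satisfies $\Psi(\sigma_i\mathbf x)=A_i(x_i)\Psi(\mathbf x)$, as does the first column of $F$. So $g_0-\eta_2$ is invariant under $\sigma_i$, while $g_2(\sigma_i\mathbf x)=x_ig_2$. For $i=4$, (a) gives
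$$g_0(\sigma_4\mathbf x)=g_0+y^{-2}-y^2,\qquad g_2(\sigma_4\mathbf x)=g_2+(y^{-1}-y)(1+g_0+y^{-2}).$$
Since $\eta_2(\sigma_4\mathbf x)=y^2\eta_2$, the polynomial $\phi=g_2-y(g_0-\eta_2)$ is invariant under $\sigma_4$. It also satisfies $\phi(\sigma_i\mathbf x)=x_i\phi$ for $i\le3$. By uniqueness, $\phi=0$. Therefore
$$\Psi-\big(1+u^2(\eta_2-g_0)\big)(F_{00},F_{10},F_{20})^t=\big(O(u^4),O(u^3),O(u^5)\big)^t.$$

For small $u_0$, the matrix $F$ is holomorphic and invertible in a neighbourhood of the closed polydisc. We have $F^{-1}=I+O(u)$, and by (c) the last row of $F^{-1}$ is $(O(u),O(u^2),O(1))$. This proves (3.3) without the factors $|y|$. The expansion of the first column, together with $F=I+O(u)$ and $F_{21}=O(u^2|y|)$, proves (3.2) without the factor $|y|$.

Finally, by (3.1), each of $\Phi_0-1$, $c_0-1$, $c_1$, $c_2$ vanishes at $y=0$. Schwarz's lemma supplies the factors $|y|$. ∎

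### §3.2 Functional equations and continuation

From now on $S$ contains every prime $p\le u_0^{-2}$. At a prime $p\notin S$ we take $u=p^{-1/2}$ and $x_i=p^{-z_i}$. The group $\mathcal W$ acts linearly on $\mathbf z=(z_1,\dots,z_4)$, and each root becomes a linear form through $\mathbf x^\alpha=p^{-\alpha(\mathbf z)}$.

Let $\ell,m$ be coprime positive squarefree integers prime to $M$. Put $k(p)=1$ if $p\mid\ell$, $k(p)=2$ if $p\mid m$, and $k(p)=0$ otherwise. For a function $h$ on $\mathcal G$, define
$$Z_{\ell,m}(\mathbf z;h)=\sum_Dh(D)\frac{\prod_{i=1}^3L_S(\frac12+z_i,\chi_D)}{\big(D'/(D,m)\big)^{1/2+z_4}}\prod_{p\notin S}\Phi_{k(p)}(\chi_D(p)). \tag{3.4}$$
With $k=k(p)$, the full Euler factor at $p$ of the $D$th term is $F_{0k}+\chi_D(p)F_{1k}$ if $p\nmid D$, and $F_{2k}$ if $p\mid D$.

Let $(\cdot,\cdot)_S$ be the product of the Hilbert symbols at the places in $S$. It is a nondegenerate symmetric pairing on $\mathcal G$. Define
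$$\widehat h(a')=|\mathcal G|^{-1/2}\sum_{a\in\mathcal G}h(a)(a,a')_S,\qquad\Gamma_i(z)h=\gamma_zh\quad(i\le3),\qquad\Gamma_4(z)h=\widehat{\gamma_z\widehat h}.$$
The operators $\Gamma_i(z)$ are unitary on $\Re z=0$. Put $\mathcal P(\mathbf z)=\prod_\alpha(\alpha(\mathbf z)-\frac12)$, the product being over all $24$ roots. Call a holomorphic function on a tube domain *moderate* if it is polynomially bounded in $\Im\mathbf z$, locally uniformly in $\Re\mathbf z$.

**Proposition 3.3.** *The function $\mathcal P(\mathbf z)Z_{\ell,m}(\mathbf z;h)$ is entire and moderate, and*
$$\begin{aligned}Z_{\ell,m}(\mathbf z;h)&=m^{-z_i}Z_{\ell,m}(\sigma_i\mathbf z;\Gamma_i(z_i)h)\qquad(i\le3),\\ Z_{\ell,m}(\mathbf z;h)&=\ell^{-z_4}Z_{\ell,m}(\sigma_4\mathbf z;\Gamma_4(z_4)h).\end{aligned} \tag{3.5}$$
*If $\widehat h(1)=0$, there is no pole along $z_4=\frac12$.*

**Proof:** For a large absolute constant $C$, let
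$$\Omega=\{\Re z_1,\Re z_2,\Re z_3>-\tfrac14,\ \Re z_4>C\},\qquad\Omega'=\{\Re z_1,\Re z_2,\Re z_3>C,\ \Re z_4>-\tfrac14\}.$$
On both sets $|u^2\mathbf x^{2\alpha}|\le p^{-1/2}$ for all $\alpha>0$. By (3.1), $\Phi_0=1+O(p^{-2})$ on $\Omega$. So (3.4) converges absolutely there, and $\mathcal PZ_{\ell,m}$ is moderate on $\Omega$. The first equation in (3.5) holds term by term on $\Omega\cap\sigma_i\Omega$, by (2.1) and Proposition 3.1(a).

On $\Omega\cap\Omega'$, expanding the Euler products gives the absolutely convergent series
$$Z_{\ell,m}(\mathbf z;h)=\sum_{(n,d)=1}{}^{\!\!*}\ \Big(\sum_{e\in E}h(ed)\chi_{ed}(n)\Big)\prod_{p\mid n}F_{1k}\prod_{p\mid d}F_{2k}\prod_{p\nmid Mnd}F_{0k}.$$
Hilbert reciprocity gives $(ed,e'n)_S=\chi_{ed}(n)\chi_{e'n}(d)$ for $e,e'\in E$. In particular $E$ embeds in $\mathcal G$ as an isotropic subgroup. Since $|E|^2=|\mathcal G|$, it is its own annihilator. It follows that
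$$\sum_{e'\in E}\widehat h(e'n)\chi_{e'n}(d)=\frac{\chi_d(n)}{|E|}\sum_{a}h(a)\sum_{e'\in E}(ad,e'n)_S=\sum_{e\in E}h(ed)\chi_{ed}(n).$$
Summing over $d$ first, and writing $D=e'n$, we obtain
$$Z_{\ell,m}(\mathbf z;h)=\sum_D\widehat h(D)L_S(\tfrac12+z_4,\chi_D)\prod_{p\mid D'}F_{1k}\prod_{p\nmid MD}\big(1-\chi_D(p)uy\big)\big(F_{0k}+\chi_D(p)F_{2k}\big). \tag{3.6}$$
On $\Omega'$, for $p\nmid\ell m$, the factors in the first product are $O(p^{-3})$ by (c), and those in the second are $1+O(p^{-2})$ by (3.1). So $\mathcal PZ_{\ell,m}$ is moderate on $\Omega'$. The second equation in (3.5) follows term by term as before. In (3.6) only $D=1$ can give a pole at $z_4=\frac12$. This will prove the last assertion once the continuation is known.

Bochner's theorem [Hö, Theorem 2.5.10] extends a holomorphic function on a connected tube to its convex hull. A moderate function has a moderate extension. To see this, restrict to a connected, relatively compact base, and divide by a high power of $\prod(z_i+C')$, with $C'$ large, to get a bounded function $\phi$. The extension of $\phi$ takes no new value $c$, because $1/(\phi-c)$ would extend as well.

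Suppose now that $\mathcal PZ_{\ell,m}$ is moderate, for every $h$, on a convex tube $U\supset\Omega\cup\Omega'$. By (3.5) and (2.2) we get a moderate function on $U'=\sigma_iU\cap\{\Re z_i<\frac14\}$. The two functions agree on an open subset of the convex set $U\cap U'$, hence on all of it. So we may replace $U$ by the convex hull of $U\cup U'$.

Put $U_0=\Omega\cap\Omega'$. If $U\supset wU_0$ and $\sigma_iw$ is longer than $w$, then $\Re z_i<0$ on $\sigma_iwU_0$. Hence $U'\supset\sigma_iwU_0$. Following a reduced word for the longest element, we reach a convex tube containing $U_0$ and $-U_0$. This tube is $\mathbb C^4$. ∎

We also need the functional equation for the longest element. Put
$$\lambda=z_1+z_2+z_3+2z_4,\qquad\mu=2z_1+2z_2+2z_3+3z_4.$$
The form $\lambda$ is fixed by $\sigma_1,\sigma_2,\sigma_3$, and $\sigma_4$ decreases it by $z_4$. The form $\mu$ is fixed by $\sigma_4$, and $\sigma_i$ decreases it by $z_i$ for $i\le3$. Composing (3.5) along a reduced word therefore gives
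$$Z_{\ell,m}(\mathbf z;h)=\ell^{-2\lambda(\mathbf z)}m^{-2\mu(\mathbf z)}Z_{\ell,m}(-\mathbf z;\Gamma(\mathbf z)h). \tag{3.7}$$
Here $\Gamma(\mathbf z)$ is a product of operators $\Gamma_i(\alpha(\mathbf z))$, one for each positive root $\alpha$.

## §4. The series over fundamental discriminants

### §4.1 A mean square estimate on the critical line

Put
$$\Lambda(m)=1+\sum_D\frac{L_S(\frac12,\chi_D)^4}{(D'/(D,m))^{1+\epsilon}}.$$
Summing over $m$ first, and using the divisor bound and (2.4), we find that
$$\sum_m{}^{*}\,\Lambda(m)m^{-1-\epsilon}<\infty. \tag{4.1}$$

**Proposition 4.1.** *For fixed $h$ and $R,T\ge1$,*
$$\sum_{\substack{\ell\le R\\(\ell,m)=1}}{}^{\!\!*}\ \int_{-T}^T|Z_{\ell,m}(0,0,0,it;h)|^2dt\ll(mRT)^\epsilon\,m^3R^2T^4\Lambda(m).$$

**Proof:** Apply $\sigma_4,\sigma_1,\sigma_2,\sigma_4$ in turn:
$$(0,0,0,it)\to(it,it,it,-it)\to(-it,it,it,0)\to(-it,-it,it,it)\to(0,0,2it,-it).$$
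At these points every factor in (3.5) is unitary. By linearity in $h$, it is enough to prove the estimate for $Z_{\ell,m}(0,0,2it,-it;h)$.

Put $\mathbf z_t(v)=(0,0,2it,v-it)$ and $K_0=m^3R^2T^4$. The positive roots take the following values at $\mathbf z_t(v)$:
$$0,\quad 0,\quad 2it,\qquad v-it\ \text{(four times)},\qquad v+it\ \text{(four times)},\qquad2v.$$
The last value does not involve $t$. This is the reason the length is $T^4$ rather than $T^5$.

Note that $-\mathbf z_t(-v)=\mathbf z_{-t}(v)$. For $0<\Re v\le C+1$, (2.2) shows that the total multiplier in (3.7) at the point $\mathbf z_t(-v)$ has norm
$$\ll(\ell^4m^6T^8)^{\Re v}(1+|v|)^{10\Re v}\le K_0^{2\Re v}(1+|v|)^{10\Re v}.$$
Integrate the function
$$Z_{\ell,m}(\mathbf z_t(v);h)\,K_0^v\,\frac{\mathcal P(\mathbf z_t(v))}{\mathcal P(\mathbf z_t(0))}\,\frac{e^{v^2}}v$$
along the lines $\Re v=\pm(C+1)$. Its only pole is at $v=0$. The quotient of polynomials is $O((1+|v|)^{18})$, uniformly in $t$. Apply (3.7) on the left-hand line. It follows that $Z_{\ell,m}(\mathbf z_t(0);h)$ is a sum of $O(1)$ integrals
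$$\int_{(C+1)}\omega(\ell,t,v)\,K_0^v\,Z_{\ell,m}(\mathbf z_{\pm t}(v);\mathbf 1_a)\,dv,\qquad a\in\mathcal G. \tag{4.2}$$
Here $\omega$ is holomorphic in $v$ and uniformly $O(e^{-|v|})$ for $\epsilon\le\Re v\le C+1$. By symmetry in $t$ we may take the plus sign.

Insert (3.4), and write $D=em_1d$ with $m_1=(D,m)$. Split the sum according to $e$, $m_1$ and $d\sim K$. In the blocks with $K\le K_0$, move the contour to $\Re v=\epsilon$. Leave the other blocks on $\Re v=C+1$.

We must separate the correction factors from $d$. By (3.2), we can write
$$\Phi_{k(p)}(\chi_D(p))=\chi_D\big((p,\ell)\big)+\sum_{j=0,\pm1}\rho_{p,j}\,\mathbf 1_{\chi_D(p)=j}.$$
The coefficients $\rho_{p,j}$ do not depend on $D$. Uniformly in $t$ and $v$, they are $O(p^{-1-\epsilon})$ for $p\nmid\ell m$, $O(p^{-1/2})$ for $p\mid\ell$, and $O(1)$ for $p\mid m$.

Multiply out over $p$. A term is specified by a squarefree integer $r=r_0r_1r_2$, with $r_1=(r,\ell)$ and $r_2=(r,m)$, and by a value $j_p$ for each $p\mid r$. It equals
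$$\chi_D(\ell/r_1)\prod_{p\mid r}\mathbf 1_{\chi_D(p)=j_p}$$
times a coefficient that is independent of $D$ and is $\ll(mR)^\epsilon r_0^{-1-\epsilon/2}r_1^{-1/2}$.

We estimate each block in the $L^2$ norm over $(\ell,t)$. Minkowski's inequality handles $r_0$, $r_2$ and their values $j_p$ at a cost $O(m^\epsilon)$. For each $\ell$ there are $O(R^\epsilon)$ choices of $r_1$ and its values $j_p$, and we apply Cauchy's inequality to these. We then put $\ell=r_1\ell'$. The resulting sum over $r_1\le R$ has weight $1/r_1$ and costs $O(R^\epsilon)$.

What remains is the left side of Proposition 2.3, in the variable $\ell'$ and with $m_1$ in place of $m$. Its coefficients $a_d$ are independent of $\ell'$ and $t$, and satisfy
$$|a_d|\le L_S(\tfrac12,\chi_{em_1d})^2d^{-1/2-\Re v},\qquad\text{so}\qquad\sum_{d\sim K}|a_d|^2\ll K^{\epsilon-2\Re v}\Lambda(m).$$
Since $m_1R^2T^4\le K_0$, the contribution of the block to (4.2) has norm
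$$\ll(KK_0)^\epsilon\Big(\frac{K_0}K\Big)^{\Re v}(K+K_0)^{1/2}\Lambda(m)^{1/2}.$$
The sum over $e$, $m_1$ and dyadic $K$ is $\ll K_0^{1/2+\epsilon}\Lambda(m)^{1/2}$, as required. ∎

### §4.2 Removing the correction factors

Define
$$Z^\flat(z;h)=\sum_Dh(D)\frac{L_S(\frac12,\chi_D)^3}{D'^{1/2+z}},\qquad h_w(a)=\prod_{p\mid M}L_p(\tfrac12,a)^3\,\mathfrak f_p(a)^{-w}.$$
Then
$$Z(w)=Z^\flat(w-\tfrac12;h_w), \tag{4.3}$$
and $h_w$ is entire in $w$ and bounded in vertical strips.

The Euler factors of the terms of $Z^\flat$ are given by the vector $\Psi=F\cdot(c_0,c_1,c_2)^t$, evaluated at $x_1=x_2=x_3=1$ and $y=p^{-z}$. Multiplying out over $p\notin S$ gives
$$Z^\flat(z;h)=\sum_{(\ell,m)=1}{}^{\!\!*}\ c_{\ell,m}(z)\,Z_{\ell,m}(0,0,0,z;h),\qquad c_{\ell,m}=\prod_{p\mid\ell}c_1\prod_{p\mid m}c_2\prod_{p\nmid M\ell m}c_0. \tag{4.4}$$
For $\Re z>C$ the rearrangement is absolutely convergent, by (3.2) and (3.3).

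Fix a small $\delta>0$, and take $\epsilon$ much smaller than $\delta$. By (3.3), $c_{\ell,m}$ is holomorphic in $\Re z>0$, and
$$c_{\ell,m}(z)\ll_\delta\ell^{-3/2-\delta/2}m^{-5/2-\delta/2}\qquad(\Re z\ge\delta). \tag{4.5}$$

Put $\Pi(z)=(z-\frac12)^8(z-\frac14)(z+1)^{-11-\delta}$. By Proposition 3.3, $\Pi(z)Z_{\ell,m}(0,0,0,z;h)$ is holomorphic and polynomially bounded on $0\le\Re z\le C+1$. We claim that, for $0\le\sigma\le C+1$,
$$\sum_{\substack{\ell\sim R\\(\ell,m)=1}}{}^{\!\!*}\ \int_{(\sigma)}|\Pi(z)Z_{\ell,m}(0,0,0,z;h)|^2|dz|\ll(mR)^\epsilon m^3R^2\Lambda(m). \tag{4.6}$$
For $\sigma=0$ this follows from Proposition 4.1 by dyadic summation. For $\sigma=C+1$ it follows from (3.4), where the convexity bound gives $Z_{\ell,m}\ll\ell^\epsilon m$. The three lines theorem for $L^2$ norms gives the remaining values of $\sigma$.

By (4.5), (4.6) and Cauchy's inequality, the part of $\Pi Z^\flat$ with a given $m$ and $\ell\sim R$ has $L^2$ norm
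$$\ll R^{-\delta/2+\epsilon}m^{-1-\delta/2+\epsilon}\Lambda(m)^{1/2}$$
on every line $\Re z=\sigma$ with $\delta\le\sigma\le C+1$. By (4.1), these bounds are summable over $m$ and dyadic $R$.

By the mean value property on discs, the series for $\Pi Z^\flat$ therefore converges uniformly on $2\delta\le\Re z\le C+\frac12$. So $\Pi Z^\flat$ is holomorphic and bounded there, and it has bounded $L^2$ norm on vertical lines. Since $\delta$ is arbitrary, (4.3) gives the continuation and both bounds of Theorem 1.3. The pole at $w=1$ has order seven by [D–G–H, Theorem 4.13]. It remains to find the sign of the residue at $\frac34$.

### §4.3 The pole at $3/4$

By [D–W, Theorem 1.1], the series $\sum L(\frac12,\chi_{8d})^3d^{-w}$ over odd squarefree $d>0$ has a simple pole at $w=\frac34$ with negative residue, about $-0.0034$. We compare our residue with theirs.

Applying $\sigma_4$ and then $\sigma_1,\sigma_2,\sigma_3$ gives
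$$Z_{\ell,m}(0,0,0,z;h)=\ell^{-z}m^{-3z}Z_{\ell,m}\big(-z,-z,-z,2z;\ \gamma_z^3\,\Gamma_4(z)h\big).$$
The only factor of $\mathcal P$ that vanishes at $(-\frac14,-\frac14,-\frac14,\frac12)$ is $z_4-\frac12$. Write $\gamma=\gamma_{1/4}$. By the last assertion of Proposition 3.3, the residue at $z=\frac14$ vanishes whenever
$$\mathcal R(h):=\sum_{a\in\mathcal G}\widehat{\gamma^3}(a)\,\gamma(a)\,\widehat h(a)$$
does. By (4.4), the residue of $Z^\flat(z;h)$ is therefore a fixed multiple of $\mathcal R(h)$.

If $h$ is a product of local functions, then $\mathcal R(h)$ is a product of local sums. The function $h$ for the family of [D–W] is $h_{3/4}$ restricted to the positive class at $\infty$ and to the classes of conductor $8$ at $2$. So it suffices to show that the local sums at $\infty$ and $2$ are positive for both families. Below, $\gamma$ and $h$ denote the local factors.

At $\infty$ we have $\gamma(1)>0$ and $\gamma(-1)/\gamma(1)=\tan(\pi/8)$, so $\widehat{\gamma^3}>0$. For both families $\widehat h$ is nonnegative and not identically zero. Hence both sums are positive.

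At $2$ the approximate values are as follows.

| class | $1$ | $5$ | conductor $4$ (two classes) | conductor $8$ (four classes) |
|---|---|---|---|---|
| $\gamma$ | $2.548$ | $0.866$ | $0.707$ | $0.595$ |
| $h_{3/4}$ | $39.80$ | $0.201$ | $0.354$ | $0.210$ |

For each of $\gamma^3$ and $h_{3/4}$, the value at $1$ exceeds the sum of the other seven values. Their transforms are therefore positive, and so is our local sum. For the family of [D–W], $\widehat h$ is a positive multiple of $\mathbf 1_{1}-\mathbf 1_{5}$. Its local sum is positive because $\widehat{\gamma^3}(1)>\widehat{\gamma^3}(5)>0$ and $\gamma(1)>\gamma(5)>0$.

The two residues thus have the same sign. This proves Theorem 1.3, and shows that $b_\kappa<0$. ∎

## §5. Weighted and unweighted estimates

Fix $0\le\kappa\le\frac32$. Choose a smooth function $\phi$, supported in $[-1,1]$, with integral $1$ and with vanishing moments of orders $1,2,3$. Then $\psi(s)=\int\phi(\xi)e^{s\xi}d\xi$ is $1+O(|s|^4)$ near $0$ and decays rapidly on vertical lines. For large $x$ and $x^{1/5}\le T\le x^{1/4}$, put
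$$I(x)=\frac1{2\pi i}\int_{(1/2+\epsilon)}Z(w)H_\kappa(w)\psi(w/T)x^w\,dw,\qquad\Sigma_j(x)=\sum_{|d|\le3x}\frac{|L(\frac12,\chi_d)|^j}{\big(1+T\big||d|/x-1\big|\big)^{5/2}}.$$

**Lemma 5.1.** *We have $\mathcal E_\kappa(x)=I(x)+O\big(x^{1/2}+T^{-\kappa}\Sigma_3(x)\big)$.*

**Proof:** Let $\omega(y)=(1-y)^\kappa$ for $0<y\le1$, and $\omega(y)=0$ for $y>1$. The smoothed weight
$$\omega_T(y)=\int\omega(ye^{-\xi/T})\phi(\xi)\,d\xi$$
has Mellin transform $H_\kappa(w)\psi(w/T)$. Both weights vanish for $y>1+4/T$, and both are $O(T^{-\kappa})$ for $|1-y|\le4/T$. For $y<1-4/T$, Taylor's formula and the moment conditions give $\omega-\omega_T\ll T^{-4}(1-y)^{\kappa-4}$. In all cases
$$\omega(y)-\omega_T(y)\ll T^{-\kappa}(1+T|1-y|)^{-5/2}.$$
So replacing $\omega$ by $\omega_T$ in (1.1) costs $O(T^{-\kappa}\Sigma_3(x))$.

Now apply Mellin inversion, and move the contour to $\Re w=\frac12+\epsilon$ using Theorem 1.3. The residues differ from the main terms of (1.1) by $O(x^{1+\epsilon}T^{-4})$, which is $O(x^{1/2})$. ∎

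**Proof of Theorem 1.1:** On the contour, $H_\kappa(w)\ll|w|^{-1-\kappa}$. By Theorem 1.3 and Cauchy's inequality, the integral of $|Z|$ over $|\Im w|\le T_1$ is $\ll T_1^{5/2+\epsilon}$ for $T_1\ge1$. Hence
$$I(x)\ll x^{1/2+\epsilon}T^{3/2-\kappa}.$$
Proposition 2.4 and (2.4) give
$$\Sigma_2(x)\ll x^{1+\epsilon}/T,\qquad\Sigma_4(x)\ll x^{1+\epsilon}. \tag{5.1}$$
Therefore $\Sigma_3\le(\Sigma_2\Sigma_4)^{1/2}\ll x^{1+\epsilon}T^{-1/2}$. Taking $T=x^{1/4}$ in Lemma 5.1 proves (a).

The bound (1.3) gives $\Sigma_3\ll x^{1+\epsilon}/T$ instead. Taking $T=x^{1/5}$ proves (b). ∎

**Proof of Theorem 1.2:** Let $\kappa\le1$, and take $T=X^{1/4}$ for all $x\in[X,2X]$. Plancherel's theorem and Theorem 1.3 give
$$\frac1X\int_X^{2X}|I(x)|^2dx\ll X^{1+2\epsilon}\int_{(1/2+\epsilon)}|Z(w)H_\kappa(w)\psi(w/T)|^2|dw|\ll X^{1+\epsilon}T^{2-2\kappa}.$$
Integrating term by term and using (2.4), we see that the average of $\Sigma_4(x)$ over $[X,2X]$ is $\ll X^{1+\epsilon}/T$. By (5.1), the average of $\Sigma_3^2\le\Sigma_2\Sigma_4$ is then $\ll X^{2+\epsilon}/T^2$. Lemma 5.1 now yields
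$$\frac1X\int_X^{2X}\mathcal E_\kappa(x)^2dx\ll X^{1+\epsilon}T^{2-2\kappa}+X^{2+\epsilon}T^{-2-2\kappa}\ll X^{(3-\kappa)/2+\epsilon}.$$
This proves both upper bounds.

For the lower bound, let $W\ge0$ be smooth, nonzero and supported in $[1,2]$. Shift the contour in the integral of $Z(w)\widetilde W(w+1)X^{w+1}/w$ from $\Re w=2$ to $\Re w=\frac12+\epsilon$. We find
$$\int\Big(\sum_{|d|\le x}L(\tfrac12,\chi_d)^3-xP_0(\log x)\Big)W\Big(\frac xX\Big)dx=b_0\widetilde W(\tfrac74)X^{7/4}+O(X^{3/2+\epsilon}).$$
Since $b_0\ne0$, Cauchy's inequality gives the lower bound. ∎
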